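\documentclass[12pt,leqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\ocap}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\begin{document}

\title[Finite-to-one maps for amenable group actions]
{Mean dimension and optimal finite-to-one maps\\for amenable group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many points an equivariant map from a minimal action of mean dimension $a<d$ to the shift on $([0,1]^d)^G$ may be forced to identify. The answer is the largest prime power not exceeding $d/(d-a)$. The lower bound holds for every infinite amenable group. The upper bound holds for free minimal actions with the uniform Rokhlin property and comparison, in particular for all free minimal actions of abelian groups.
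\end{abstract}

\maketitle

\section{Introduction}
Mean dimension measures how many real parameters per element of the acting group are needed to describe a point of a dynamical system. It was proposed by Gromov \cite{Gromov} and developed by Lindenstrauss and Weiss \cite{LW}, and it governs whether a system can be reconstructed from $d$ real measurements taken along its orbits. Here we study the range in which the measurements are too few for an exact reconstruction, and ask how much ambiguity has to be accepted.

Let $G$ be a countably infinite amenable group acting on a compact metric space $X$, and let $d$ be a positive integer. The group acts on $([0,1]^d)^G$ by the \textbf{shift} $(gx)_h=x_{hg}$. The continuous equivariant maps from $X$ to this shift are exactly the maps
$$I_f:X\to([0,1]^d)^G,\quad x\mapsto(f(gx))_{g\in G},$$
with $f\in C(X,[0,1]^d)$. The \textbf{multiplicity} of a map is the supremum of the cardinalities of its fibers.

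Multiplicity one is the embedding problem, about which much is known. Improving a theorem of Lindenstrauss \cite{Lindenstrauss}, Gutman and Tsukamoto \cite{GT} embedded every minimal $\mathbb Z$-action of mean dimension less than $d/2$. This was extended to $\mathbb Z^k$ by Gutman, Qiao and Tsukamoto \cite{GQT}, and by Naryshkin \cite{Naryshkin} to free actions of amenable groups with the uniform Rokhlin property and comparison (URPC; see Subsection \ref{subsec:castles}). Gutman and Liu \cite{GutmanLiu} showed that the embeddings are generic under the same hypothesis; see also Shi \cite{Shi}. The threshold $d/2$ cannot be raised, by examples of Lindenstrauss and Tsukamoto \cite{LT} for $\mathbb Z$ and of Jin, Park and Qiao \cite{JPQ} for all infinite amenable groups.

In dimension theory, the Menger--N\"obeling embedding theorem is the first case of a theorem of Hurewicz \cite{Hurewicz}: if a compact metric space has dimension $n<d$, then a generic map from it to $[0,1]^d$ has multiplicity at most $d/(d-n)$. As a statement about generic maps this is sharp for all $n$ and $d$, because $r$ transverse $n$-discs in $\mathbb R^d$ meet stably whenever $r(d-n)\le d$. The dynamical counterpart is the following problem.

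\begin{question}\label{question}
Let $0\le a<d$. What is the least integer $r$ such that every free minimal $G$-action of mean dimension $a$ admits an equivariant map of multiplicity at most $r$ to the shift on $([0,1]^d)^G$?
\end{question}

\begin{remark}
Freeness cannot be omitted. Take the $\mathbb Z$-action given by Theorem \ref{lower} below for $a=d$, and let $\mathbb Z^2$ act through its first coordinate. The resulting action is minimal and has mean dimension zero, and every $I_f$ has an infinite fiber.
\end{remark}

The closest earlier result is due to Levin \cite{Levin}. For minimal $\mathbb Z$-actions he obtained equivariant maps of multiplicity at most
$$\Big\lfloor\frac{d}{d-a}\Big\rfloor\cdot\frac{d}{d-a}.$$
For $a<d/2$ this recovers the embedding theorem, but in general it is about the square of the bound of Hurewicz. In the other direction, the examples in \cite{LT,JPQ} give $r\ge2$ at $a=d/2$. To our knowledge it was not known, even for $\mathbb Z$, whether the bound of Hurewicz is valid or what the correct value is.

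It turns out that the bound of Hurewicz is valid but not always optimal. Counting $1$ as a prime power, put
$$q(a,d)=\text{the largest prime power not exceeding }\frac{d}{d-a}.$$

\begin{theorem}\label{upper}
Let $(X,G)$ be a free minimal action of a countably infinite amenable group, with URPC and with $a=\mdim(X,G)<d$. Then the maps $f$ for which $I_f$ has multiplicity at most $q(a,d)$ form a dense $G_\delta$ subset of $C(X,[0,1]^d)$.
\end{theorem}

\begin{theorem}\label{lower}
Let $G$ be a countably infinite amenable group and $0<a\le d$. There is a free minimal $G$-action with URPC and of mean dimension $a$ such that every continuous equivariant map from it to $([0,1]^d)^G$ has
\begin{enumerate}
\item a fiber with at least $q(a,d)$ points, if $a<d$;
\item a fiber containing a nondegenerate continuum, if $a=d$.
\end{enumerate}
\end{theorem}

Free minimal actions of abelian groups have URPC \cite{Naryshkin}. So \textit{for $\mathbb Z$, and for every countably infinite abelian group, the answer to Question \ref{question} is $q(a,d)$.} Its first values are as follows.
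$$\begin{array}{c|cccccc}
a/d&[0,\frac12)&[\frac12,\frac23)&[\frac23,\frac34)&[\frac34,\frac45)&[\frac45,\frac67)&[\frac67,\frac78)\\[2pt]\hline
q(a,d)&1&2&3&4&5&7
\end{array}$$
For $a=5d/6$, Levin's bound is $36$, the formula of Hurewicz suggests $6$, and the true value is $5$. For a general amenable group we obtain the same answer within the class of URPC actions. Whether this class contains all free minimal actions is an open problem \cite{GutmanLiu}, which we do not settle.

Theorem \ref{lower} rests on the idea of Jin, Park and Qiao \cite{JPQ}, which has its origin in \cite{LW,LT}. One builds a minimal system in which a set of coordinates stays free. The density of this set decreases to the critical value, but at each finite stage it is large enough to absorb the boundary of a F\o lner set, so that a finite dimensional obstruction survives. We replace their obstruction to embeddings by an obstruction to multiplicity less than $q$. We also organize the construction over a Cantor action, in the manner of Toeplitz flows \cite{Downarowicz}.

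Theorem \ref{upper} exploits the other side of the same picture. Minimality forces certain coordinates to be almost constant, and an arbitrarily small perturbation turns them into an extra channel of low rate. Recording a tiling in the signal is an idea from \cite{GT}; doing so on a sparse set, with the help of comparison, is due to Naryshkin \cite{Naryshkin}. Our additional observation is that two more real numbers per tile remove the $j$-fold points whenever $j$ is not a prime power and there are no $(j+1)$-fold points. This uses the strengthening of \"Ozaydin's theorem \cite{Ozaydin} by Avvakumov, Karasev and Skopenkov \cite{AKS}.

Section \ref{sec:prelim} fixes the terminology and proves the finite dimensional statements that we need. Theorem \ref{upper} is proved in Section \ref{sec:upper}, and Theorem \ref{lower} in Section \ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}
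\subsection{Group actions}
From now on $G$ is a countably infinite amenable group with identity $e$. A \textbf{$G$-action} $(X,G)$ is an action by homeomorphisms on a nonempty compact metric space. It is \textbf{free} if all stabilizers are trivial, and \textbf{minimal} if all orbits are dense. We use the notation $I_f$ for continuous $f$ with values in any Euclidean space. All norms are supremum norms, and finite products of metric spaces carry the maximum metric. A set is \textbf{$\epsilon$-separated} if its distinct points are at distance at least $\epsilon$.

A nonempty finite set $S\subset G$ is \textbf{$(F,\eta)$-invariant} if $|FS\triangle S|<\eta|S|$. A property holds for \textbf{sufficiently invariant} sets if it holds for all $(F,\eta)$-invariant sets, for some finite $F\subset G$ and some $\eta>0$. Equivalently, it holds eventually along every F\o lner sequence. Sufficiently invariant sets are as large as we please.

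The \textbf{capacity} $\ocap(C)$ of a closed set $C\subset X$ is the supremum of $\mu(C)$ over the invariant probability measures $\mu$. For every F\o lner sequence $\{T_n\}$,
\begin{equation}\label{capacity}
\ocap(C)=\lim_{n\to\infty}\max_{x\in X}\frac{|\{g\in T_n:gx\in C\}|}{|T_n|}.
\end{equation}
Capacity is subadditive, and it is continuous along decreasing sequences of closed sets. In a free action, finite sets have capacity zero, and hence have closed neighborhoods of arbitrarily small capacity. In a free minimal action there are no isolated points, and the measures of a nonempty open set are bounded away from zero.

\subsection{Castles and comparison}\label{subsec:castles}
A \textbf{castle} is a finite family of pairs $(S_i,V_i)$, with $S_i\subset G$ finite and $V_i\subset X$ open, such that all the sets $sV_i$ $(s\in S_i)$ are pairwise disjoint. Replacing $(S_i,V_i)$ by $(S_is^{-1},sV_i)$ for some $s\in S_i$, we always arrange that $e\in S_i$.

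A free action has the \textbf{uniform Rokhlin property} \cite{Niu} if for all finite $F\subset G$ and $\eta>0$ there is a castle with $(F,\eta)$-invariant shapes $S_i$ and $\ocap(X\setminus\bigcup_iS_iV_i)<\eta$. It has \textbf{comparison} if the following holds. Whenever $C$ is closed, $U$ is open and $\mu(C)<\mu(U)$ for all invariant probability measures $\mu$, there are finitely many open sets $O_j$ covering $C$, and elements $g_j\in G$, such that the sets $g_jO_j$ are pairwise disjoint subsets of $U$. The two properties together are called \textbf{URPC}.

We quote three facts. The group $G$ has a free action on the Cantor set \cite{HM}, and hence a free minimal one. Every free action of $G$ on the Cantor set has URPC \cite{GlasnerLiu}. Extensions of free actions with URPC have URPC \cite{Naryshkin}.

\subsection{Topological dimension and mean dimension}
Let $(K,\rho)$ be a compact metric space. A continuous map on $K$ is an \textbf{$\epsilon$-embedding} if its fibers have diameter less than $\epsilon$. We write $\Widim_\epsilon(K,\rho)$ for the least dimension of a polyhedron that receives an $\epsilon$-embedding of $K$. It is also the least $n$ such that $K$ has a finite open cover, by sets of diameter less than $\epsilon$, in which each point belongs to at most $n+1$ members. By \cite[Lemma 3.2]{LW},
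\begin{equation}\label{cube}
\Widim_\epsilon([0,1]^n)=n\qquad(0<\epsilon<1).
\end{equation}

\begin{lemma}\label{continuum}
If $m<n$, every continuous map $\Psi:[0,1]^n\to\mathbb R^m$ is constant on some continuum of diameter at least $1/2$.
\end{lemma}
\begin{proof}
Otherwise each fiber is a finite disjoint union of closed sets of diameter less than $1/2$. Each point of the image then has a neighborhood whose preimage is a finite disjoint union of open sets of diameter less than $1/2$. Refine these neighborhoods to a finite cover in which each point lies in at most $m+1$ members, pull it back, and split its members. This gives $\Widim_{1/2}([0,1]^n)\le m$, contrary to \eqref{cube}.
\end{proof}

For an action $(X,G)$ with metric $\rho$ and a finite set $S\subset G$, put $\rho_S(x,y)=\max_{s\in S}\rho(sx,sy)$. The \textbf{mean dimension} is
$$\mdim(X,G)=\sup_{\epsilon>0}\lim_{n\to\infty}\frac{\Widim_\epsilon(X,\rho_{T_n})}{|T_n|}.$$
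The limit exists and does not depend on the F\o lner sequence $\{T_n\}$ \cite{LW}. In particular, for all $\epsilon,\eta>0$, sufficiently invariant sets $S$ satisfy $\Widim_\epsilon(X,\rho_S)\le(\mdim(X,G)+\eta)|S|$.

\subsection{Multiple points of continuous maps}
Our first proposition is the usual general position argument, in a form that tolerates the loss of some coordinates.

\begin{proposition}\label{general}
Let $(K,\rho)$ be a compact metric space, $n=\Widim_\epsilon(K,\rho)$, $r\ge2$, and $\Lambda$ a finite set. Let $\Psi:K\to\mathbb R^\Lambda$ be continuous, and suppose that $\rho(x,y)<\epsilon$ implies $\|\Psi(x)-\Psi(y)\|<\theta/2$. Then there is a continuous $\Phi:K\to\mathbb R^\Lambda$ with $\|\Phi-\Psi\|<\theta$ and with the following property. For every $\Lambda'\subset\Lambda$ with $(r-1)|\Lambda'|>rn$, no fiber of $x\mapsto\Phi(x)|_{\Lambda'}$ contains $r$ points that are $\epsilon$-separated.
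\end{proposition}
\begin{proof}
Cover $K$ by nonempty open sets $B_1,\dots,B_k$ of diameter less than $\epsilon$, with each point in at most $n+1$ of them. Take a subordinate partition of unity $\{\psi_i\}$ and points $y_i\in B_i$. If $\|v_i-\Psi(y_i)\|<\theta/2$ for all $i$, then $\Phi=\sum_i\psi_iv_i$ satisfies $\|\Phi-\Psi\|<\theta$.

For $\epsilon$-separated points $x_1,\dots,x_r$, the sets $\sigma_l=\{i:\psi_i(x_l)>0\}$ are nonempty, pairwise disjoint and of size at most $n+1$. Fix such sets $\sigma_1,\dots,\sigma_r$ and a set $\Lambda'$. Probability vectors $t_l$ on $\sigma_l$ $(1\le l\le r)$ depend on at most $rn$ parameters. For fixed $t_1,\dots,t_r$, the requirement that $\sum_{i\in\sigma_l}t_{l,i}v_i|_{\Lambda'}$ be independent of $l$ consists of $(r-1)|\Lambda'|$ independent linear equations in $(v_1,\dots,v_k)$. So the tuples $(v_i)$ that satisfy it for some $t_1,\dots,t_r$ form a semialgebraic set of positive codimension. Choose $(v_i)$ outside these finitely many sets.
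\end{proof}

Prime powers enter through the next two theorems. We write $\mathfrak S_j$ for the symmetric group.

\begin{theorem}[\cite{Ozaydin,Volovikov}]\label{volovikov}
Let $p$ be prime and $\Gamma=(\mathbb Z/p)^k$. Let $V$ be a real representation of $\Gamma$ of dimension $N$ without nonzero fixed vectors. Every equivariant map from an $(N-1)$-connected finite free $\Gamma$-complex to $V$ has a zero.
\end{theorem}

\begin{theorem}[{\cite[Section 2]{AKS}}]\label{aks}
Suppose that $j$ is not a prime power. Every finite simplicial complex with a free simplicial action of $\mathfrak S_j$, of any dimension, admits an equivariant map to
$$(\mathbb R^2)^j\setminus\{(w,\dots,w):w\in\mathbb R^2\}.$$
\end{theorem}

A compact Hausdorff space with a free action of $\mathfrak S_j$ maps equivariantly to a finite join $\mathfrak S_j*\cdots*\mathfrak S_j$, by a partition of unity. So Theorem \ref{aks} applies to such spaces as well.

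\begin{proposition}\label{reduction}
Suppose that $j$ is not a prime power. Let $\Phi$ be a continuous map from a compact metric space $(K,\rho)$ to a metrizable space, and assume that no fiber of $\Phi$ contains $j+1$ points that are $\epsilon$-separated. Then there is a continuous $u:K\to\mathbb R^2$ such that no fiber of $(\Phi,u)$ contains $j$ points that are $4\epsilon$-separated.
\end{proposition}
\begin{proof}
Let $T\subset K^j$ be the compact set of tuples $t=(x_1,\dots,x_j)$ whose entries lie in one fiber of $\Phi$ and are at pairwise distance at least $4\epsilon$. We may assume that $T\ne\emptyset$. By hypothesis, every point of the fiber containing $t$ is at distance less than $\epsilon$ from some $x_l$. It is then at distance more than $3\epsilon$ from the other entries. Hence, if $t,t'\in T$ lie in the same fiber, there is a unique permutation $\pi$ with $\rho(x_l,x'_{\pi(l)})<\epsilon$ for all $l$, and all other distances $\rho(x_l,x'_k)$ exceed $3\epsilon$.

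Write $t\sim t'$ if $t$ and $t'$ lie in the same fiber and $\rho(x_l,x_l')\le2\epsilon$ for all $l$. This relation is closed. It says that $\pi$ is the identity, so it is also transitive. Thus $T/{\sim}$ is a compact Hausdorff space, and $\mathfrak S_j$ acts freely on it by permuting entries. Theorem \ref{aks} gives an equivariant continuous map $w=(w_1,\dots,w_j):T\to(\mathbb R^2)^j$ that is constant on equivalence classes and avoids the diagonal.

The value $w_l(t)$ depends only on the point $x_l$. Indeed, if $x_l=x'_k$, then $t$ and $t'$ lie in the same fiber and $\pi(l)=k$. Since $t\sim(x'_{\pi(1)},\dots,x'_{\pi(j)})$, equivariance gives $w_l(t)=w_k(t')$. So $u(x_l)=w_l(t)$ defines a function on the compact set $K_0$ of all entries of tuples in $T$. It is continuous, because the projection to the first entry is a quotient map from $T$ onto $K_0$. Extend $u$ to $K$ by the Tietze theorem. For every $t\in T$, the values $u(x_1),\dots,u(x_j)$ are not all equal.
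\end{proof}

The last proposition is the obstruction used in Theorem \ref{lower}. It is a relative of the generalized van Kampen--Flores theorem \cite{Sarkaria,Volovikov2}, and its proof uses the constraint method of \cite{BFZ}. What matters for us is that all the points are separated in \textit{one and the same} coordinate.

Let $q\ge2$ be a prime power. Let $\Delta$ be the standard simplex with $3q-2$ vertices, with one half of the $\ell^1$-metric, and let $P$ be its $1$-skeleton. Edges are isometric to $[0,1]$, and points of disjoint faces are at distance $1$.

\begin{proposition}\label{tverberg}
If $(q-1)m<qn$, then for every continuous $\Psi:P^n\to\mathbb R^m$ there are $u_1,\dots,u_q\in P^n$ with $\Psi(u_1)=\cdots=\Psi(u_q)$, and an index $i$ such that the coordinates $u_{1,i},\dots,u_{q,i}$ are at pairwise distance $1$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be the elementary abelian group of order $q$. It acts on $\Delta^q$ by permuting the factors simply transitively. Let $B\subset\Delta^q$ be the union of all products of $q$ pairwise disjoint faces. It is a free $\Gamma$-complex of dimension $2q-2$, and it is $(2q-3)$-connected \cite{BSS}. Put
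$$Y=\{(y_1,\dots,y_q)\in\Delta^q:y_l\in P\text{ for some }l\}.$$
Among $q$ pairwise disjoint faces, one has at most two vertices, so $B\subset Y$. The contractible complex $\Delta^q$ is obtained from $Y$ by attaching cells of dimension at least $2q$, so $Y$ is $(2q-2)$-connected.

Fix a vertex $o$ of $\Delta$. The cells of $B\times[0,1]$ are permuted freely and have dimension at most $2q-1$. Extending cell by cell, we therefore obtain an equivariant map
$$\phi:B\times[0,1]\to Y,\qquad\phi(b,0)=(o,\dots,o),\quad\phi(b,1)=b.$$

The $n$-fold join $B^{*n}$ is a free $\Gamma$-complex and is $(n(2q-1)-2)$-connected. For a point $\sum_it_ib_i$ of it, define $u_1,\dots,u_q\in\Delta^n$ by
$$(u_{1,i},\dots,u_{q,i})=\phi\big(b_i,\;t_i/\max\nolimits_kt_k\big)\qquad(1\le i\le n).$$
Extend $\Psi$ continuously to $\Delta^n$, and consider the vectors
$$\big(\Psi(u_l),\dist(u_{l,1},P),\dots,\dist(u_{l,n},P)\big)\in\mathbb R^{m+n}\qquad(1\le l\le q).$$
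Subtracting their average gives an equivariant map from $B^{*n}$ to a representation of dimension $N=(q-1)(m+n)$ without nonzero fixed vectors. The inequality $(q-1)m<qn$ says that $N-1\le n(2q-1)-2$. By Theorem \ref{volovikov}, the $q$ vectors coincide at some point.

At that point the values $\Psi(u_l)$ agree. For each $i$, the numbers $\dist(u_{l,i},P)$ agree, and one of them is zero because $\phi$ takes values in $Y$. So all $u_l$ lie in $P^n$. For an index $i$ with $t_i$ maximal, we have $(u_{1,i},\dots,u_{q,i})\in B$.
\end{proof}

\section{A proof of Theorem \ref{upper}}\label{sec:upper}
The argument has four parts. Part 1 opens the extra channel, and uses only freeness and minimality. Part 2 reaches the bound of Hurewicz on the towers of a castle. Part 3 lowers this bound to $q(a,d)$ and defines the perturbation, which is checked in Part 4.

Let $\rho$ be a metric on $X$, and put $q=q(a,d)$ and $M=\lfloor d/(d-a)\rfloor$. Then $(M+1)a<Md$, so we may fix $\eta>0$ with
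\begin{equation}\label{eta}
(M+1)(a+\eta)<M\big(1-(M+1)\eta\big)d.
\end{equation}
For $\epsilon>0$, let $\mathcal O_\epsilon$ be the set of $f\in C(X,[0,1]^d)$ such that no fiber of $I_f$ contains $q+1$ points that are $\epsilon$-separated. It is open by compactness, and the set in Theorem \ref{upper} is $\bigcap_n\mathcal O_{1/n}$. By the Baire theorem, it suffices to show that $\mathcal O_\epsilon$ is dense.

Fix $\epsilon>0$ and a continuous $f_0:X\to(0,1)^d$. Let $\delta>0$ be smaller than the distance from $f_0(X)$ to the boundary of the cube. We look for $f\in\mathcal O_\epsilon$ with $\|f-f_0\|<\delta$. Choose an $\epsilon$-embedding $\beta:X\to[0,1]^k$, for instance from the distances to a sufficiently dense finite set, and put
$$D=k+2M+2,\qquad\theta=\delta/4.$$

\bigskip
\noindent\textbf{Part 1: An extra channel.}

\begin{lemma}\label{channel}
There are a nonempty open set $W\subset X$ and a closed set $E\subset X$ with $\ocap(E)<\eta$ that have the following property. For every continuous $f_1:X\to\mathbb R^d$ with $\|f_1-f_0\|<\theta$, there is a continuous $h:X\to\mathbb R^d$ such that
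\begin{enumerate}
\item $h=f_1$ outside $E$;
\item for every continuous $v:X\to[0,1]^D$ vanishing outside $W$, there is a continuous $f$ with $\|f-f_0\|<\delta$ such that $I_f(x)=I_f(x')$ implies both $I_h(x)=I_h(x')$ and $I_v(x)=I_v(x')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only the first coordinate, indicated by a superscript $1$, will be changed. Fix $x_0\in X$ and put
$$\lambda=f_0^1(x_0),\qquad O=\{x\in X:|f_0^1(x)-\lambda|<\theta\}.$$
By minimality there is a finite $Q_0\subset G$ such that $Q_0x$ meets $O$ for every $x$. Let $Q=\{b_1,\dots,b_N\}$ be a union of $D+2$ pairwise disjoint right translates of $Q_0$. Then
\begin{equation}\label{visits}
|\{n:b_nx\in O\}|\ge D+2\qquad(x\in X).
\end{equation}
By freeness and continuity, $x_0$ has an open neighborhood $U$ such that
\begin{enumerate}
\item[(U.1)] $gU\cap U=\emptyset$ for all $g\in Q^{-1}QQ^{-1}Q\setminus\{e\}$;
\item[(U.2)] $|f_0^1(b_ny)-f_0^1(b_nx_0)|<\theta$ for all $y\in U$ and all $n$;
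\item[(U.3)] the set $E=Q\overline U$ has capacity less than $\eta$.
\end{enumerate}
In particular the sets $b_nU$ are pairwise disjoint. Take a continuous $\tau:X\to[0,1]$, with compact support in $U$, that equals $1$ on a nonempty open set $W$.

An open interval of length $6\theta$ is not contained in $[\lambda-2\theta,\lambda+2\theta]$. So we can choose $\kappa>0$ and pairwise disjoint intervals
$$L_n=[t_n,t_n+\kappa]\subset\big(f_0^1(b_nx_0)-3\theta,\,f_0^1(b_nx_0)+3\theta\big)\setminus[\lambda-2\theta,\lambda+2\theta].$$
Let $\chi_n(t)=\min\{1,\max\{0,Nt-n+1\}\}$ for $1\le n\le N$. For any $t$, at most one of the numbers $\chi_n(t)$ lies in $(0,1)$.

Given $f_1$, define
$$h^1(b_ny)=\big(1-\chi_n(\tau(y))\big)f_1^1(b_ny)+\chi_n(\tau(y))\,t_n\qquad(y\in U,\ 1\le n\le N),$$
and let $h=f_1$ in all other coordinates and at all other points. This map is continuous and satisfies (1). Given $v=(v_1,\dots,v_D)$, let $f$ agree with $h$ except that
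\begin{equation}\label{signal}
f^1(x)=h^1(x)+\kappa\sum_{n=1}^Dv_n(b_n^{-1}x).
\end{equation}
For $y\in U$, call the point $b_ny$ \textit{complete} if $\chi_n(\tau(y))=1$, and \textit{partial} if $0<\chi_n(\tau(y))<1$. All other points of $X$ are \textit{untouched}. The sum in \eqref{signal} is nonzero only at complete points. At an untouched point $f=f_1$. At a complete point $b_ny$ we have $f^1(b_ny)\in L_n$, and $f^1(b_ny)=t_n+\kappa v_n(y)$ if $n\le D$. At a partial point $b_ny$, the value of $f^1$ lies between $f_1^1(b_ny)$ and $t_n$. With (U.2), this gives $\|f-f_0\|<4\theta=\delta$.

We claim that for every $x\in X$, at most one of $b_1x,\dots,b_Nx$ is partial. Suppose that $b_nx=b_my$ and $b_{n'}x=b_{m'}y'$ are partial, with $y,y'\in U$. Then $y'=b_{m'}^{-1}b_{n'}b_n^{-1}b_my$, so $y'=y$ by (U.1). Both $\chi_m(\tau(y))$ and $\chi_{m'}(\tau(y))$ lie in $(0,1)$, so $m=m'$. By freeness, $n=n'$.

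Now suppose that $I_f(x)=I_f(x')$ and $x\in W$. All the points $b_nx$ are complete, so $f^1(b_nx')\in L_n$ for every $n$. By \eqref{visits} and the claim, there is $n>D$ such that $b_nx'$ lies in $O$ and is not partial. It is not untouched either, for then $|f^1(b_nx')-\lambda|<2\theta$. So it is a complete point $b_my$, and $f^1(b_nx')\in L_m$. The intervals are disjoint, hence $m=n$ and $x'=y$. Thus $x'\in U$ and $\tau(x')\ge n/N$. It follows that $b_1x',\dots,b_Dx'$ are complete, and comparing the values of $f^1$ gives $v(x)=v(x')$.

By symmetry, $v(x)=v(x')$ whenever $I_f(x)=I_f(x')$ and one of $x,x'$ lies in $W$. If neither does, both values are zero. Applying this to all translates of $x$ and $x'$, we get $I_v(x)=I_v(x')$. Then \eqref{signal} gives $I_h(x)=I_h(x')$.
\end{proof}

Fix $W$ and $E$ as in the lemma. Choose disjoint nonempty open sets $W',W''\subset W$, and $\gamma>0$ such that both have measure greater than $\gamma$ for every invariant probability measure.

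\bigskip
\noindent\textbf{Part 2: The bound of Hurewicz on a castle.}
Choose $0<\epsilon'\le4^{-M}\epsilon$ such that $\rho(x,y)<\epsilon'$ implies $\|f_0(x)-f_0(y)\|<\theta/2$. By the uniform Rokhlin property and \eqref{capacity}, there is a castle $\{(S_i,V_i)\}$ with $\ocap(X\setminus\bigcup_iS_iV_i)<\gamma$ whose shapes satisfy
\begin{enumerate}
\item[(S.1)] $|S_i|>1/\gamma$;
\item[(S.2)] $|\{s\in S_i:sx\in E\}|\le\eta|S_i|$ for all $x\in X$;
\item[(S.3)] $\Widim_{\epsilon'}(X,\rho_{S_i})\le(a+\eta)|S_i|$.
\end{enumerate}
Exhausting each $V_i$ from inside, we find compact sets $C_i\subset\Int K_i\subset K_i\subset V_i$ such that
$$R=X\setminus\bigcup_iS_i\Int C_i$$
has capacity less than $\gamma$. By (S.1), the set $C=\bigcup_iC_i$ also has capacity less than $\gamma$.

Apply Proposition \ref{general} to $(X,\rho_{S_i})$ at the scale $\epsilon'$, with $r=M+1$ and $\Psi(y)=(f_0(sy))_{s\in S_i}$. We get a map $\Phi_i:X\to(\mathbb R^d)^{S_i}$. Take a continuous $\varphi_i:X\to[0,1]$, with compact support in $V_i$, that equals $1$ on $K_i$. Put
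$$f_1(sy)=(1-\varphi_i(y))f_0(sy)+\varphi_i(y)\Phi_i(y)_s\qquad(y\in V_i,\ s\in S_i),$$
and $f_1=f_0$ outside the castle. Then $f_1$ is continuous and $\|f_1-f_0\|<\theta$. Let $h$ be the map that Lemma \ref{channel} associates with $f_1$.

\begin{lemma}\label{hurewicz}
No fiber of $I_h|_{K_i}$ contains $M+1$ points that are $\epsilon'$-separated for $\rho_{S_i}$.
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_{M+1}\in K_i$ lie in one fiber. Let $S'$ be the set of $s\in S_i$ with $sy_l\notin E$ for all $l$. For $s\in S'$, the vector $\Phi_i(y_l)_s=f_1(sy_l)=h(sy_l)$ is independent of $l$. By (S.2) we have $|S'|\ge(1-(M+1)\eta)|S_i|$. Hence \eqref{eta} and (S.3) give
$$Md|S'|>(M+1)\Widim_{\epsilon'}(X,\rho_{S_i}).$$
By the choice of $\Phi_i$, two of the points are at $\rho_{S_i}$-distance less than $\epsilon'$.
\end{proof}

\bigskip
\noindent\textbf{Part 3: Descent to a prime power.}
None of the integers $j$ with $q<j\le M$ is a prime power. Starting from Lemma \ref{hurewicz}, apply Proposition \ref{reduction} on $(K_i,\rho_{S_i})$ successively for $j=M,M-1,\dots,q+1$. Each step adds two real coordinates to the map and multiplies the scale by $4$. The sets $K_i$ are pairwise disjoint and $4^{M-q}\epsilon'\le\epsilon$. After rescaling, adding constant coordinates and extending, we thus obtain a single continuous $u:X\to[0,1]^{2M}$ with the following property for every $i$.
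\begin{enumerate}
\item[$(\ast)$] No fiber of $(I_h,u)|_{K_i}$ contains $q+1$ points that are $\epsilon$-separated for $\rho_{S_i}$.
\end{enumerate}

Apply comparison to the pairs $(C,W')$ and $(R,W'')$. We get open sets $O_1,\dots,O_m$ and elements $g_1,\dots,g_m$ such that the sets $g_jO_j$ are pairwise disjoint subsets of $W$, the sets $O_j$ with $j\le m'$ cover $C$, and those with $j>m'$ cover $R$. After intersecting the first family with the disjoint sets $\Int K_i$ and renumbering, we may assume that each $O_j$ with $j\le m'$ lies in a single $K_i$.

Choose continuous functions $\tau_j:X\to[0,1]$, with compact support in $O_j$, such that the sets $\{\tau_j=1\}$ cover $C$ for $j\le m'$ and cover $R$ for $j>m'$. Define $v:X\to[0,1]^D$ by
$$v(g_jy)=\tau_j(y)\cdot\big(1,\;j/m,\;\beta(y),\;u(y)\big)\qquad(y\in O_j),$$
and $v=0$ elsewhere. It is continuous and vanishes outside $W$. Let $f$ be the map given by Lemma \ref{channel}(2). Then $\|f-f_0\|<\delta$, so $f$ takes values in $[0,1]^d$.

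\bigskip
\noindent\textbf{Part 4: The map $f$ belongs to $\mathcal O_\epsilon$.}
We first show that
\begin{equation}\label{decode}
\begin{gathered}
I_f(y)=I_f(y')\text{ and }\tau_j(y)=1\quad\text{imply}\\
y'\in O_j,\qquad\beta(y')=\beta(y),\qquad u(y')=u(y).
\end{gathered}
\end{equation}
Lemma \ref{channel} gives $v(g_jy')=v(g_jy)$. The first coordinate shows that $g_jy'=g_{j'}y''$ for some $j'$ and $y''$ with $\tau_{j'}(y'')=1$. The second coordinate shows that $j'=j$, so $y''=y'$. The remaining coordinates give \eqref{decode}.

Suppose that $x_1,\dots,x_{q+1}$ are $\epsilon$-separated and lie in one fiber of $I_f$. If $x_1\in R$, then $\tau_j(x_1)=1$ for some $j$. By \eqref{decode} we get $\beta(x_1)=\beta(x_2)$, which is impossible for an $\epsilon$-embedding.

So $s^{-1}x_1\in C_i$ for some $i$ and some $s\in S_i$. The points $y_l=s^{-1}x_l$ lie in one fiber of $I_f$, and hence in one fiber of $I_h$. They are $\epsilon$-separated for $\rho_{S_i}$. Choose $j\le m'$ with $\tau_j(y_1)=1$; then $O_j\subset K_i$. By \eqref{decode}, all the $y_l$ lie in $K_i$ and have the same value of $u$. This contradicts $(\ast)$, and Theorem \ref{upper} is proved.\qed

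\section{A constructive proof of Theorem \ref{lower}}\label{sec:lower}
We construct the action in Part 1, prove its minimality in Part 2, compute its mean dimension in Part 3, and find the large fibers in Part 4.

The construction depends on a compact polyhedron $(A,\rho_A)$ and a density $\alpha\in(0,1)$.
\begin{itemize}
\item If $a<d$, put $q=q(a,d)$, $\alpha=a/d$ and $A=P^d$. Here $P$ is the graph of Proposition \ref{tverberg} if $q\ge2$, and $P=[0,1]$ if $q=1$. Note that $\alpha\ge(q-1)/q$.
\item If $a=d$, put $\alpha=1/2$ and $A=[0,1]^{2d}$.
\end{itemize}
In both cases $k=\dim A$ satisfies $\alpha k=a$, and $A$ contains an isometric copy of $[0,1]^k$. Fix a point $o\in A$ and finite $(1/n)$-dense sets $A_n\subset A$. Fix finite sets $e\in F_1\subset F_2\subset\cdots$ with union $G$. Let $(Z,G)$ be a free minimal action on the Cantor set, with a metric $\rho_Z$.

\bigskip
\noindent\textbf{Part 1: Construction of $(X,G)$.}
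We define clopen sets $Z=H_0\supset H_1\supset\cdots$, finite sets $\emptyset=Z_0\subset Z_1\subset\cdots$, and a locally constant function $\xi:Z\setminus H_n\to A$ that is extended at each step. They will satisfy
\begin{equation}\label{holes}
Z_n\subset H_n,\qquad\alpha<\ocap(H_n)\le\alpha+\frac1n\qquad(n\ge1).
\end{equation}
The set $H_n$ marks the coordinates that are still free, and the points of $Z_n$ are protected at all later steps. Suppose that $H_{n-1}$, $Z_{n-1}$ and $\xi|_{Z\setminus H_{n-1}}$ are given, with $\ocap(H_{n-1})>\alpha$.

\medskip
\textbf{Step (a): protecting a surplus.}
By \eqref{capacity}, there are an $(F_n,1/n)$-invariant set $T_n$ and a point $z_n\in Z$ such that $J_n=\{g\in T_n:gz_n\in H_{n-1}\}$ satisfies
\begin{equation}\label{surplus}
|J_n|>\alpha|F_nT_n|.
\end{equation}
Put $Z_n=Z_{n-1}\cup J_nz_n$.

\medskip
\textbf{Step (b): displaying all words.}
Take a partition $\mathcal B_n$ of $Z$ into nonempty clopen sets of diameter less than $1/n$, so fine that the following holds for every $B\in\mathcal B_n$ and $g\in F_n$. Either $gB\subset H_{n-1}$, or $gB$ misses $H_{n-1}$ and $\xi$ is constant on it.

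For each pair $(B,w)\in\mathcal B_n\times A_n^{F_n}$ pick a point of $B$. Since $B$ is uncountable, we can take these points in distinct orbits, none of which meets $Z_n$. By freeness, they have clopen neighborhoods $W_{B,w}\subset B$ such that all the sets $gW_{B,w}$ $(g\in F_n)$ are pairwise disjoint and miss $Z_n$, and such that their union has capacity less than $\ocap(H_{n-1})-\alpha$.

Whenever $g\in F_n$ and $gB\subset H_{n-1}$, remove $gW_{B,w}$ from $H_{n-1}$ and set $\xi=w_g$ on it. The remaining clopen set $H'$ contains $Z_n$ and has capacity greater than $\alpha$.

\medskip
\textbf{Step (c): lowering the density.}
Choose a clopen neighborhood of $Z_n$ of capacity at most $\alpha$. Partition the part of $H'$ outside it into finitely many clopen sets of capacity less than $1/n$. Remove these from $H'$ one at a time, and stop as soon as the capacity is at most $\alpha+1/n$, possibly before removing any. Set $\xi=o$ on the removed sets, and let $H_n$ be what is left. By subadditivity, \eqref{holes} holds.

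\medskip
Put $H=\bigcap_nH_n$. Then $\xi$ is continuous on the open set $Z\setminus H$, and $J_nz_n\subset H$ for all $n$. Define
$$X=\{(z,x)\in Z\times A^G:x_g=\xi(gz)\text{ whenever }gz\notin H\}.$$
This set is closed, and it is invariant under the product of the action on $Z$ and the shift. It is an extension of $Z$, so the action on it is free and has URPC. We use the metric
$$\rho\big((z,x),(z',x')\big)=\rho_Z(z,z')+\sum_{g\in G}\omega_g\rho_A(x_g,x'_g),$$
where the weights $\omega_g>0$ are summable and $\omega_e=1$.

For $u\in A^{J_n}$, let $\iota_n(u)=(z_n,x)$, where $x_g=u_g$ for $g\in J_n$, $x_g=\xi(gz_n)$ if $gz_n\notin H$, and $x_g=o$ otherwise. The map $\iota_n:A^{J_n}\to X$ is continuous, and
\begin{equation}\label{expanding}
\rho\big(t\iota_n(u),t\iota_n(u')\big)\ge\rho_A(u_t,u'_t)\qquad(t\in J_n).
\end{equation}

\bigskip
\noindent\textbf{Part 2: Minimality of $(X,G)$.}
Let $\mathcal N$ be a neighborhood of $(z,x)\in X$. For large $n$, it contains every $(z',x')\in X$ with $\rho_Z(z,z')<1/n$ and $\rho_A(x_g,x_g')\le1/n$ for all $g\in F_n$. Let $B\in\mathcal B_n$ contain $z$, and choose $w\in A_n^{F_n}$ with $\rho_A(w_g,x_g)\le1/n$ for all $g\in F_n$.

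Consider any $(z',x')\in X$ with $z'\in W_{B,w}$, and any $g\in F_n$. If $gB\subset H_{n-1}$, then $x'_g=w_g$. Otherwise $x'_g=\xi(gz')=\xi(gz)=x_g$. Hence $(z',x')\in\mathcal N$. Every orbit in $Z$ enters $W_{B,w}$, so every orbit in $X$ enters $\mathcal N$.

\bigskip
\noindent\textbf{Part 3: Mean dimension of $(X,G)$.}
The sets $T_n$ form a F\o lner sequence. By \eqref{expanding}, \eqref{cube} and \eqref{surplus}, for $0<\epsilon<1$ we have
$$\Widim_\epsilon(X,\rho_{T_n})\ge k|J_n|>\alpha k|T_n|.$$
So $\mdim(X,G)\ge a$.

For the converse, fix $\epsilon>0$ and $n$. Choose a finite set $F\ni e$ and a clopen partition of $Z$ with the following two properties. Each atom either lies in $H_n$, or misses $H_n$ and carries a constant value of $\xi$. Moreover, points $(z,x)$ and $(z',x')$ are at distance less than $\epsilon$ whenever $z,z'$ lie in the same atom and $x|_F=x'|_F$.

For a finite set $T\subset G$, record the atoms containing $gz$ for all $g\in FT$, together with the values $x_g$ for those $g\in FT$ with $gz\in H_n$. These data determine $x|_{FT}$. So they define an $\epsilon$-embedding of $(X,\rho_T)$ into a finite disjoint union of powers of $A$, and
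$$\Widim_\epsilon(X,\rho_T)\le k\max_{z\in Z}|\{g\in FT:gz\in H_n\}|.$$
As $T$ runs through a F\o lner sequence, so does $FT$, and $|FT|/|T|\to1$. By \eqref{capacity} and \eqref{holes}, we get $\mdim(X,G)\le k(\alpha+1/n)$ for every $n$. Hence $\mdim(X,G)=a$.

\bigskip
\noindent\textbf{Part 4: Large fibers.}
Let $f:X\to[0,1]^d$ be continuous, and define
$$\Psi_n:A^{J_n}\to\mathbb R^{d|F_nT_n|},\qquad u\mapsto\big(f(g\iota_n(u))\big)_{g\in F_nT_n}.$$

Suppose first that $a<d$. There is nothing to prove if $q=1$, so let $q\ge2$. The domain of $\Psi_n$ is $P^{d|J_n|}$, and \eqref{surplus} gives
$$(q-1)\,d|F_nT_n|\le q\alpha\,d|F_nT_n|<q\,d|J_n|.$$
By Proposition \ref{tverberg}, there are points $u_1,\dots,u_q$ in one fiber of $\Psi_n$, and an element $t\in J_n$, such that $(u_1)_t,\dots,(u_q)_t$ are at pairwise distance $1$. Put $y_{n,l}=t\iota_n(u_l)$. By \eqref{expanding}, these $q$ points are $1$-separated. Since $F_nt\subset F_nT_n$, we also have
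$$f(gy_{n,1})=\cdots=f(gy_{n,q})\qquad(g\in F_n).$$
Pass to a subsequence along which each $y_{n,l}$ converges. The limits are $q$ distinct points in one fiber of $I_f$. This proves (1).

Suppose finally that $a=d$. The domain of $\Psi_n$ is a cube of dimension $2d|J_n|>d|F_nT_n|$. By Lemma \ref{continuum}, $\Psi_n$ is constant on a continuum of diameter at least $1/2$. By \eqref{expanding}, for a suitable $t\in J_n$ the image $Y_n$ of this continuum under $u\mapsto t\iota_n(u)$ has diameter at least $1/2$. For every $g\in F_n$, the function $y\mapsto f(gy)$ is constant on $Y_n$. A subsequence of the $Y_n$ converges in the Hausdorff metric, and its limit is a nondegenerate continuum on which $I_f$ is constant. This proves (2).\qed

\end{document}
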